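\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ri}{\mathrm{Ri}}
\newcommand{\vr}{\varrho}
\newcommand{\de}{\partial}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}
\newcommand{\bn}{\mathbf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\tY}{\tilde Y}
\newcommand{\tth}{\tilde\theta}
\newcommand{\br}[1]{[\![#1]\!]}

\title{The hydrostatic limit of stratified fluids under the Miles--Howard condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free-surface Euler equations for a stably stratified fluid, with or without the thickness diffusivity $\kappa$ of Gent and McWilliams. For $\kappa=0$ we prove that the hydrostatic equations are locally well-posed in Sobolev spaces, with a finite loss of derivatives, for data of any size whose Richardson number stays above $1/4$. We also justify the hydrostatic limit for such data, with an error of the order of the shallow-water parameter. If the Richardson number stays above $1$, both results hold uniformly in $\kappa\in[0,1]$, and the limit $\kappa\to0$ is justified as well. Both thresholds are sharp. The main tool is an energy estimate for the half-order antiderivative of the unknowns along the flow.
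\end{abstract}

\maketitle

\section{Introduction}

A layer of heterogeneous incompressible fluid, lying between a flat bottom and a free surface, obeys
\begin{equation}\label{euler}
\begin{aligned}
\de_t\rho+(U+U_\star)\cdot\nabla_{x,z}\rho&=0,\qquad \nabla_{x,z}\cdot U=0,\\
\rho\big(\de_tU+((U+U_\star)\cdot\nabla_{x,z})U\big)+\nabla_{x,z}P+g\rho\, e_z&=0 .
\end{aligned}
\end{equation}
Here $x\in\R^d$ is horizontal, $z$ is vertical, and $U=(u,w)$. The bottom is impermeable. The surface moves with $U+U_\star$ and has constant pressure. The field
\[
U_\star=\kappa\Big(\de_z\frac{\nabla_x\rho}{\de_z\rho},\,-\nabla_x\cdot\frac{\nabla_x\rho}{\de_z\rho}\Big),\qquad\kappa\ge0,
\]
is the eddy-induced velocity of Gent and McWilliams \cite{GM}, and $\kappa=0$ gives the Euler equations. The \emph{hydrostatic equations} are obtained by dropping the vertical acceleration. They should describe the flow when the shallow-water parameter $\mu$, the square of the aspect ratio, is small.

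\emph{We justify this approximation without the help of diffusivity, under a pointwise lower bound on the Richardson number $\Ri=-g\de_z\rho/(\rho|\de_zu|^2)$.}

\subsection{Results on the hydrostatic equations and hydrostatic limit}
Without dissipation, the hydrostatic equations can be solved for analytic data \cite{KTVZ}. In two-dimensional homogeneous fluids they can be solved in Sobolev spaces for convex velocity profiles \cite{MW}. For stratified shear flows, Miles \cite{Mi} and Howard \cite{Ho} showed that there is no growing mode if $\Ri\ge1/4$.

The closest work to ours is by Bianchini and Duch\^ene \cite{BD}. For $\kappa>0$ they prove Sobolev well-posedness of the hydrostatic equations and convergence at rate $O(\mu)$, provided $\mu M_0^2\lesssim\kappa$. Their time interval has length of order $(1+\kappa^{-1}(|\underline u'|_{L^2}^2+M_0^2))^{-1}$, where $\underline u$ is a background current and $M_0$ is the size of the perturbation. It shrinks to zero with $\kappa$. They leave open the well-posedness for $\kappa=0$, even under the strict Miles--Howard condition.

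For $\kappa=0$ and a rigid lid, Desjardins, Lannes and Saut \cite{DLS} and Fradin \cite{Fr} obtain a lifespan for the non-hydrostatic equations that is uniform in $\mu$ when the amplitude and the shear are $O(\sqrt\mu)$. For two hydrostatic layers, uniformity in $\kappa$ is proved in \cite{ABD}. Bianchini, Coti Zelati and Ertzbischoff \cite{BCE} prove ill-posedness, and failure of the hydrostatic limit, near certain stably stratified Boussinesq flows with $\Ri<1/4$. They conjecture that the Miles--Howard condition plays here the role of the Penrose condition in plasma physics. Luo and Du \cite{LD} show that the second Picard iterate loses a derivative even near the rest state. To our knowledge, no well-posedness result in finite regularity was available for the stratified hydrostatic equations without dissipation.

\subsection{Plan of the paper}
Section~\ref{S2} states the results. Section~\ref{S3} treats the linearized system. Section~\ref{S4} deduces well-posedness and convergence. Section~\ref{S5} shows that the thresholds are sharp. Commutator estimates are proved in Appendix~\ref{SA}.

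\section{Main results}\label{S2}

\subsection{The model in isopycnal coordinates}
As in \cite{BD}, the density takes constant values $0<\rho_0<\rho_1$ at the surface and at the bottom, and $\vr\in I=(\rho_0,\rho_1)$ serves as the vertical coordinate. Let $\eta$ be the height of the isopycnal above the bottom and $h=-\de_\vr\eta>0$. Write $\nabla=\nabla_x$ and $D_a=\de_t+a\cdot\nabla$. In dimensionless variables, \eqref{euler} becomes
\begin{equation}\label{sys}
\de_th+\nabla\cdot(hv)=0,\qquad \vr\big(D_vu+\mu(D_vw)\nabla\eta\big)+\nabla\psi=0,
\end{equation}
where
\begin{equation}\label{defs}
\begin{gathered}
v=u-\kappa\frac{\nabla h}h,\qquad \eta=\int_\vr^{\rho_1}h\,d\vr',\qquad w=D_u\eta-\kappa\Delta\eta,\\
\psi=\rho_0\eta|_{\vr=\rho_0}+\int_{\rho_0}^\vr\big(\eta+\mu\vr'hD_vw\big)\,d\vr'.
\end{gathered}
\end{equation}
This is the non-hydrostatic system of \cite{BD}, written for the total unknowns and $\psi=P+\vr\eta$. The formula for $w$ is the integrated incompressibility condition, and the formula for $\psi$ is the integrated vertical momentum equation. The hydrostatic system is the case $\mu=0$. Every shear flow $(\underline h(\vr),\underline u(\vr))$ is a steady solution, and the Richardson number is $h/(\vr|\de_\vr u|^2)$.

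\subsection{Our main results}
Fix $d\ge1$ and an integer $k\ge2$. Let
\[
X^s=H^k(I;H^s(\R^d)),\qquad X^s_T=H^k\big(I;H^s((0,T)\times\R^d)\big),
\]
and define
\[
\Ri_\kappa=\tfrac14\quad\text{if }\kappa=0,\qquad\qquad \Ri_\kappa=1\quad\text{if }\kappa>0 .
\]

\begin{theorem}\label{T1}
There are integers $s_0,p$, depending only on $d$ and $k$, with the following property. Let $s\ge s_0$ be an integer, $s_1=ps$, and $M,h_\star,\delta>0$. There exist $T,C,\mu_0>0$ such that, for all $\kappa\in[0,1]$ and $\mu\in[0,\mu_0]$, all shear flows $(\underline h,\underline u)$ and all data $(h_0,u_0)$ with
\[
|(\underline h,\underline u)|_{H^k(I)}+|(h_0-\underline h,u_0-\underline u)|_{X^{s_1}}\le M,\qquad h_0\ge h_\star,
\]
and
\begin{equation}\label{MH}
h_0\ge(\Ri_\kappa+\delta)\,\vr\,|\de_\vr v_0|^2,\qquad v_0=u_0-\kappa\nabla h_0/h_0,
\end{equation}
system \eqref{sys}--\eqref{defs} has a unique solution with these data such that $(h-\underline h,u-\underline u)\in X^s_T$ and $\inf h>0$. It satisfies $h\ge h_\star/4$ and $\|(h-\underline h,u-\underline u)\|_{X^s_T}\le C$. For $\kappa=\mu=0$ one may take $s_1=s+p$.
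\end{theorem}

\begin{theorem}\label{T2}
The constants in Theorem~\ref{T1} can be chosen so that the following holds. If $(h_0,u_0,\kappa,\mu)$ and $(h_0',u_0',\kappa',\mu')$ satisfy its assumptions with the same shear flow, then
\[
\|(h-h',u-u')\|_{X^s_T}\le C\big(|(h_0-h_0',u_0-u_0')|_{X^{s_1}}+|\kappa-\kappa'|+|\mu-\mu'|\big).
\]
\end{theorem}

For $\kappa=0$, condition \eqref{MH} is the strict Miles--Howard condition. Under it, the hydrostatic equations are well-posed, and the free-surface Euler equations converge to them at rate $O(\mu)$ on a fixed time interval. If the Richardson number of $(h_0,u_0)$ is bounded below by a constant larger than $1$, then \eqref{MH} holds for all small $\kappa$. The convergence is then $O(\kappa+\mu)$, with no relation between the two parameters.

One might expect $1/4$ to suffice for $\kappa>0$ as well. It does not.

\begin{theorem}\label{T3}
Let $\mu=0$.
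\begin{enumerate}
\item For each $R<1/4$ there are a smooth shear flow with $\Ri\ge R$ and a number $\lambda$ with $\operatorname{Re}\lambda>0$ such that, for $\kappa=0$ and every $\xi>0$, the linearized system has a nonzero solution of the form $e^{\xi(ix_1+\lambda t)}(\dot h,\dot u)(\vr)$.
\item For each $R<1$ the same holds for every $\kappa>0$, with $\xi=1/\kappa$. The shear flow and $\lambda$ do not depend on $\kappa$.
\end{enumerate}
Consequently, Theorems~\ref{T1} and~\ref{T2} cannot both hold if either value of $\Ri_\kappa$ is lowered.
\end{theorem}

Thus thickness diffusivity makes some flows with $1/4<\Ri<1$ unstable on the time scale $\kappa$, which is the time scale of \cite{BD}. Destabilization by viscosity above $\Ri=1/4$ was found by Miller and Lindzen \cite{ML}. The value $1$ also occurs in the formal stability criterion of \cite{AHMR}, which concerns a different problem.

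Our theorems lose derivatives, and we have not optimized the loss. They do not cover $\delta=0$. For fixed $\kappa>0$ they do not replace the hydrostatic existence theorem of \cite{BD}, which loses no derivative and needs no condition on the shear.

\subsection{Strategy of the proofs}
Howard's proof \cite{Ho} divides the stream function by $(\underline u-c)^{1/2}$. We read this factor as half a material derivative, which makes sense around any flow. For example, linearize the system with $\kappa=\mu=0$ around a shear flow, and put $\mathsf U=D_{\underline u}^{-1/2}\dot u$ and $\mathsf H=D_{\underline u}^{-1/2}\dot\eta$. The identity $[\de_\vr,D_{\underline u}^{-1/2}]=-\frac12\underline u'\cdot\nabla D_{\underline u}^{-3/2}$ shows formally that
\[
\iint\big(\vr\underline h|\mathsf U|^2+\mathsf H^2+\vr\,\mathsf H\,\underline u'\cdot\mathsf U\big)\,dx\,d\vr+\rho_0\int\mathsf H^2|_{\vr=\rho_0}\,dx
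\]
is conserved. The first integrand is positive definite exactly when $\Ri>1/4$. An energy of this type was used near the Couette flow in \cite{BCD}.

Section~\ref{S3} turns this into an estimate with variable coefficients. We test the equations with a field that satisfies the incompressibility constraint exactly, so no pressure estimate is needed. When $\kappa>0$ we include half of the diffusion in the material derivative, in the spirit of the two-velocity entropies of \cite{BDZ}. The nonlinear problem is then solved by a Nash--Moser iteration. The use of the particle displacement and of Nash--Moser for free-surface flows follows Lindblad \cite{Li}.

\subsection{Notation and conventions}
For $T\in(0,1]$, $\|\cdot\|_s$ is the norm of $H^k(I;H^s((-1,T)\times\R^d))$, and $E^s$ is the subspace of functions vanishing for $t<0$. The usual tame product and composition estimates hold for these norms, uniformly in $T$.

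We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2$ in all the variables, and $(\cdot,\cdot)_0$ and $|\cdot|_0$ for those on $\{\vr=\rho_0\}$. A vector $Y\in\R^d\times\R$ has components $(Y_{\rm h},Y_{\rm v})$. The symbol $\de^\alpha$ denotes derivatives in $(t,x)$ only. The integers $n$ and $\ell$ are large and depend only on $d$ and $k$. Unless stated otherwise, constants are independent of $\kappa,\mu,T$ and of the weight $\gamma$ introduced below.

\section{The linearized system}\label{S3}

We take $q=hv$ as the unknown, with background value $\underline q=\underline h\,\underline u$. Then
\[
h=h_0-\int_0^t\nabla\cdot q\,dt',\qquad u=\frac{q+\kappa\nabla h}h,
\]
and \eqref{sys} reduces to
\[
\Phi(q):=\vr\big(D_vu+\mu(D_vw)\nabla\eta\big)+\nabla\psi=0.
\]
Put $Q_s=\|(q-\underline q,h-\underline h)\|_s$. This section proves the following result.

\begin{proposition}\label{Plin}
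Given $M,h_\star,\delta>0$, there is $\mu_0>0$ such that the following holds for $\kappa\in[0,1]$ and $\mu\in[0,\mu_0]$. Assume that $|(\underline h,\underline u)|_{H^k}+Q_{2\ell}\le M$, that $h\ge h_\star$, and that $h\ge(\Ri_\kappa+\delta)\vr|\de_\vr v|^2$ for $t\in[0,T]$. Then for $F\in E^{2\ell}$ the equation $\Phi'(q)\dot q=F$ has a unique solution $\dot q\in E^\ell$. For every $s\ge0$,
\begin{equation}\label{tame}
\|\dot q\|_s\le C(s,M,h_\star,\delta)\big(\|F\|_{s+\ell}+Q_{s+\ell}\|F\|_\ell\big).
\end{equation}
\end{proposition}

\subsection{Reformulation in terms of the displacement}
Call $Z=(\Xi,\theta)$ \emph{admissible} if $\de_\vr\theta=\nabla\cdot\Xi$ and $\theta|_{\vr=\rho_1}=0$. Set $Y=\Lambda Z:=(\Xi,\sqrt\mu\,\theta)$. For a horizontal vector field $a$, define
\[
\bS_aZ=\Big(\de_t\Xi+\sum_i\de_i(a_i\Xi)-(\Xi\cdot\nabla)a+\theta\,\de_\vr a,\ \ \de_t\theta+\nabla\cdot(a\theta)\Big).
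\]
With $\mathrm d(Z)=\de_\vr\theta-\nabla\cdot\Xi$, a direct computation gives
\begin{equation}\label{defect}
\mathrm d(\bS_aZ)=\de_t\mathrm d(Z)+\nabla\cdot\big(a\,\mathrm d(Z)\big).
\end{equation}

Dots denote variations, all of which vanish for $t<0$. Given $\dot q$, let $\Xi$ solve
\begin{equation}\label{disp}
\de_t\Xi+\sum_i\de_i(u_i\Xi)-(\Xi\cdot\nabla)u-\kappa\Delta\Xi=h\dot u .
\end{equation}
Taking the divergence shows that $-\nabla\cdot\Xi$ solves the same transport-diffusion equation as $\dot h$. Hence $\dot h=-\nabla\cdot\Xi$, and $Z=(\Xi,\dot\eta)$ is admissible. Conversely, any $\Xi$ determines $\dot u$ by \eqref{disp}, $\dot h=-\nabla\cdot\Xi$, and $\dot q=h\dot u+\dot hu-\kappa\nabla\dot h$.

Let $B=D_vw$. We have
\begin{gather*}
\dot v=\dot u+\kappa\nabla(h^{-1}\nabla\cdot\Xi),\qquad \dot w=(D_u-\kappa\Delta)\theta+\dot u\cdot\nabla\eta,\\
(D_vu)\dot{}=D_v\dot u+\dot v\cdot\nabla u,\qquad \dot B=D_v\dot w+\dot v\cdot\nabla w .
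\end{gather*}
Introduce $\mathfrak p=\dot\psi+\mu\vr B\theta$, a good unknown in the sense of Alinhac, and integrate by parts in the formula for $\dot\psi$. This gives
\begin{equation}\label{strong}
\Phi'(q)\dot q=(\bL Y)_{\rm h}+\nabla\mathfrak p,\qquad
\mathfrak p=b\theta|_{\vr=\rho_0}+\int_{\rho_0}^\vr\big(\beta\theta+\sqrt\mu(\bL Y)_{\rm v}\big)d\vr',
\end{equation}
where $\beta=1+\mu\de_\vr(\vr B)$, $b=\rho_0(1+\mu B|_{\vr=\rho_0})$, and
\[
\bL Y=\Big(\vr\big((D_vu)\dot{}+\mu\dot B\nabla\eta-\mu\theta\nabla B\big),\ \sqrt\mu\,\vr h\dot B\Big).
\]
Since $D_u=D_v+\kappa c\cdot\nabla$ with $c=\nabla h/h$, the formulas above show that
\begin{equation}\label{Lform}
\bL=\bG D_v(D_u-\kappa\Delta)+P_0,\qquad
\bG Y\cdot Y=\frac\vr h\Big(|Y_{\rm h}|^2+(hY_{\rm v}+\sqrt\mu\,\nabla\eta\cdot Y_{\rm h})^2\Big).
\end{equation}
Here $\bG$ is a symmetric matrix, and $P_0$ is a combination of $D_v$, $\kappa\nabla^2$, $\kappa\nabla$ and $1$ with matrix coefficients. By \eqref{strong}, the equation $\Phi'(q)\dot q=F$ is equivalent to
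\begin{equation}\label{weak}
\mathsf a(Z,Z'):=(\bL Y,Y')+(\beta\theta,\theta')+(b\theta,\theta')_0=(F,\Xi')\quad\text{for all admissible }Z'.
\end{equation}

Put $\bn=(\de_\vr v,0)$. For $\mu_0$ small, the assumptions give $\delta'>0$ such that, for $t\in[0,T]$,
\begin{equation}\label{pos}
\bG\ge\delta',\qquad\beta,b\ge\delta',\qquad \Ri_\kappa\,\bG\bn\cdot\bn\le(1-\delta')\beta .
\end{equation}
We extend the coefficients from $[0,T]$ to all $t\in\R$, keeping \eqref{Lform}, $u=v+\kappa c$, and \eqref{pos} with a smaller $\delta'$. After applying an extension operator, \eqref{pos} holds on a neighbourhood of $[0,T]$ of uniform size, because the coefficients are Lipschitz in $t$. In this neighbourhood we first cut off $v$ and $c$. We then interpolate $(\bG,\beta,b,P_0)$ with $(\mathrm{Id},1,1,0)$. The coefficients are thus constant for $|t|\ge2$.

Let $\mathfrak a_j$ be $1$ plus the $L^\infty_\vr W^{j,\infty}_{t,x}$ norm of all these coefficients and of $\de_\vr v,\de_\vr c$. As $k\ge2$, we have $\mathfrak a_j\lesssim1+Q_{j+n}$. In particular $\mathfrak a_n\lesssim1$.

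\subsection{A priori energy estimate}
In this subsection and the next, we replace $Z$ and $F$ by $e^{-\gamma t}Z$ and $e^{-\gamma t}F$, so that $\de_t$ becomes $\de_t+\gamma$ in $\bL$. Set
\begin{equation}\label{ops}
\begin{gathered}
S=D_v+\tfrac12\nabla\cdot v,\qquad e=-\tfrac\kappa2\Delta,\qquad\Gamma=\gamma+e,\\
D=\gamma+S,\qquad A=\Gamma+S,\qquad J=A^{-1/2}.
\end{gathered}
\end{equation}
The operator $S$ is skew-adjoint, so $A^*=2\Gamma-A$ and $D^*=2\gamma-D$. We use the norms $\|f\|_{m,r}=\|\Gamma^rA^mf\|$ and the notation $O(\Gamma^rA^m)$ of Appendix~\ref{SA}.

Let $\cP$ be the class of combinations of $D$, $\kappa\nabla D$, $\kappa\nabla^2$, $\kappa\nabla$ and $1$ with matrix coefficients. By \eqref{Lform},
\[
\bL=\bG(D+2e)D+P,\qquad P\in\cP .
\]
Write $\tilde f=Jf$ and $V=D\tY$. The energy $\cN=\cN(Z)$ is defined by
\[
\cN^2=\|\Gamma^{1/2}V\|^2+\gamma\|\Gamma\tY\|^2+\|\Gamma^{1/2}\tth\|^2+|\Gamma^{1/2}\tth|_0^2 .
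\]
Since $A\tY=V+e\tY$ and $Y=JA\tY$,
\begin{equation}\label{small}
\|V\|+\|\Gamma\tY\|+\|A\tY\|+\|\tth\|+|\tth|_0\lesssim\gamma^{-1/2}\cN,\qquad\|Y\|\lesssim\cN .
\end{equation}

\begin{lemma}\label{Lbase}
Let $Z\in L^2(I;H^n(\R^{1+d}))$ be admissible. Suppose that
\[
\mathsf a(Z,Z')=(f,Y')+(g,\theta')+(g_0,\theta')_0
\]
for all admissible $Z'$. Then, for all large $\gamma$,
\[
\cN(Z)\lesssim\gamma^{-1/2}\big(\|Jf\|+\|AJg\|+|AJg_0|_0\big).
\]
\end{lemma}

\begin{proof}
We write $\simeq$ for equality up to $O(\gamma^{-1/4}\cN^2)$.

\emph{Step 1: conjugation by $J$.} By \eqref{A2}, conjugation by $J$ changes $D=A-e$ and $D+2e=A+e$ by $O(\Gamma A^{-1})$. It changes $\bG$ by $O(\Gamma^{1/2}A^{-1})$. Hence
\begin{equation}\label{JP}
\|JP'Y\|\lesssim\cN\quad\text{for } P'\in\cP,
\end{equation}
with a constant linear in a fixed $W^{j,\infty}$ norm of the coefficients of $P'$. Moreover
\begin{equation}\label{JL}
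J\bL Y=\bG(A+e)V+\mathfrak r,\qquad\|\mathfrak r\|\lesssim\cN,\qquad\|J\bL Y\|_{-1,1/2}\lesssim\cN .
\end{equation}

\emph{Step 2: the test function.} We have $\bS_v=S+\bN$, where $\bN$ is a block upper triangular matrix with upper right block $\de_\vr v$. Define
\[
Z^\sharp=(\Gamma-\bS_v)^{-1/2}(\Gamma+\bS_v)^{1/2}Z .
\]
The resolvents $(\lambda+\Gamma\pm\bS_v)^{-1}$, $\lambda\ge0$, preserve admissibility. Indeed, the last component of the image solves a scalar equation with coefficients Lipschitz in $\vr$, so it is $H^1$ in $\vr$ and vanishes at $\rho_1$. By \eqref{defect}, the defect $\mathrm d$ of the image solves a homogeneous equation, so it vanishes. It follows from \eqref{bala} that $Z^\sharp$ is admissible.

For any $\mathbf F$ we have $(\mathbf F,Z^\sharp)=(\mathbf J\tilde{\mathbf F},\mathbf K\tilde Z)$, where, by \eqref{A3},
\begin{align*}
\mathbf J&=(A-\bN^T)^{-1/2}A^{1/2}=1+\tfrac12\bN^TA^{-1}+O(\Gamma^{1/2}A^{-2}),\\
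\mathbf K&=(A+\bN)(A+\bN)^{-1/2}A^{1/2}=A+\tfrac12\bN+O(\Gamma^{1/2}A^{-1}).
\end{align*}
The operator $\mathbf J$ is block lower triangular and $\mathbf K$ is block upper triangular.

Take $\mathbf F=\Lambda f$ and put $\phi=A^{-1}\tilde f$. The diagonal blocks commute with $\Lambda$ and contribute $(\tilde f,A\tY)+O(\|\phi\|\|A\tY\|)$. The two off-diagonal blocks contribute
\[
\tfrac12(A\phi,\bn\tth)+\tfrac12(\bn\cdot\phi,A\tth)+O(\|\Gamma^{1/2}\phi\|\|\tth\|).
\]
In the error terms we have moved $A$ across the scalar product, using $A^*=O(A)$. Now $A+A^*=2\Gamma$ and $[A^*,\bn]=O(\Gamma^{1/2})$. Therefore
\begin{equation}\label{testf}
(f,Y^\sharp)=(\tilde f,A\tY)+(\Gamma A^{-1}\tilde f,\bn\tth)+O\big(\gamma^{-1/2}\|\tilde f\|_{-1,1/2}\,\cN\big).
\end{equation}
Taking $\mathbf F=(0,g)$ gives
\begin{equation}\label{testg}
(g,\theta^\sharp)=(\tilde g,A\tth)+O\big(\gamma^{-1/2}\|\tilde g\|\,\cN\big),
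\end{equation}
and the same holds on $\{\vr=\rho_0\}$. These formulas bound the right-hand side of the equation, with $Z'=Z^\sharp$, by $C\gamma^{-1/2}(\|Jf\|+\|AJg\|+|AJg_0|_0)\cN$. It remains to prove that $\mathsf a(Z,Z^\sharp)\gtrsim\cN^2$.

\emph{Step 3: the positive terms.} Let
\[
\br{\phi}_{\bG}^2=\gamma(\bG\phi,\phi)+\tfrac\kappa2(\bG\nabla\phi,\nabla\phi),
\]
and define $\br{\cdot}_\beta$, and $\br{\cdot}_b$ on the surface, in the same way. Integration by parts gives
\begin{equation}\label{ibp}
(\bG A\phi,\phi)=\br\phi_\bG^2+O(\|\phi\|\|\Gamma^{1/2}\phi\|).
\end{equation}
Since $J\beta\theta=\beta\tth+O(\Gamma^{1/2}A^{-1})\tth$, it follows from \eqref{testg} that
\[
(\beta\theta,\theta^\sharp)+(b\theta,\theta^\sharp)_0\simeq\br\tth_\beta^2+\br\tth_b^2 .
\]
Next, by \eqref{JL}, $(J\bL Y,A\tY)\simeq(\bG(D+2e)V,V+e\tY)$. Using \eqref{small}, $D^*=2\gamma-D$ and $[S,\bG e],[S,e]=O(\Gamma)$, we find
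\begin{align*}
(\bG(D+2e)V,V)&\simeq\gamma(\bG V,V)+2(\bG eV,V),\\
(\bG DV,e\tY)&\simeq2\gamma(\bG D\tY,e\tY)-(\bG eV,V),\\
2\gamma(\bG D\tY,e\tY)&\simeq\gamma^2\kappa(\bG\nabla\tY,\nabla\tY),\\
2(\bG eV,e\tY)&\simeq2\gamma(\bG e\tY,e\tY).
\end{align*}
The errors in the third line are bounded by $\gamma\|V\|\|\Gamma^{1/2}\tY\|+\gamma\|\Gamma^{1/2}\tY\|^2$, and $\|\Gamma^{1/2}\tY\|\lesssim\gamma^{-1}\cN$. Altogether,
\[
(J\bL Y,A\tY)\ge\br V_\bG^2+2\gamma(\bG e\tY,e\tY)-C\gamma^{-1/4}\cN^2 .
\]

\emph{Step 4: the shear term.} Put $W=A^{-1}eV$. By \eqref{JL} and $[A^{-1},\bG]=O(\Gamma^{1/2}A^{-2})$,
\[
(\Gamma A^{-1}J\bL Y,\bn\tth)\simeq\gamma(\bG(V+W),\bn\tth)+\tfrac\kappa2(\bG\nabla(V+W),\bn\nabla\tth).
\]
By \eqref{pos} and the Cauchy--Schwarz inequality, the right-hand side is at most
\[
\big((1-\delta')/\Ri_\kappa\big)^{1/2}\,\br{V+W}_\bG\,\br\tth_\beta
\]
in absolute value. If $\kappa=0$, then $W=0$. If $\kappa>0$, then $AW=eV$ and \eqref{ibp} give
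\[
\br W_\bG^2\le\br V_\bG\br W_\bG+C\gamma^{-1/2}\cN^2 .
\]
In both cases $\br{V+W}_\bG\le2\sqrt{\Ri_\kappa}\,\br V_\bG+C\gamma^{-1/4}\cN$. Hence
\[
\mathsf a(Z,Z^\sharp)\ge\br V_\bG^2+\br\tth_\beta^2-2\sqrt{1-\delta'}\,\br V_\bG\br\tth_\beta+\br\tth_b^2+2\gamma(\bG e\tY,e\tY)-C\gamma^{-1/4}\cN^2 .
\]
Since $\gamma\|\tY\|\le\|V\|$, this is $\gtrsim\cN^2$ for large $\gamma$.
\end{proof}

\subsection{Higher-order estimates}

\begin{lemma}\label{Lhigh}
Let the coefficients be smooth in $(t,x)$, and let $Z\in L^2(I;H^\infty(\R^{1+d}))$ be admissible and solve \eqref{weak}. For each $s$ there is $\gamma$, depending on $s,\mathfrak a_n,\delta'$, such that
\[
\|\Xi\|_{L^2_\vr H^s}\lesssim\|F\|_{L^2_\vr H^s}+\mathfrak a_{n+s}\|F\| .
\]
\end{lemma}

\begin{proof}
Let $\cN_s=\sum_{|\alpha|\le s}\gamma^{s-|\alpha|}\cN(\de^\alpha Z)$. The field $\de^\alpha Z$ is admissible and satisfies the hypothesis of Lemma~\ref{Lbase} with
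\[
f=(\de^\alpha F,0)-[\de^\alpha,\bL]Y,\qquad g=-[\de^\alpha,\beta]\theta,\qquad g_0=-[\de^\alpha,b]\theta .
\]
Let $\de'$ stand for any of $\gamma,\de_t,\de_{x_i}$. By the Leibniz rule, $[\de^\alpha,\bL]$ is a sum of terms $\bL^{(\alpha')}\de^{\alpha-\alpha'}$ with $\alpha'\neq0$, where $\bL^{(\alpha')}$ is obtained by applying $\de^{\alpha'}$ to the coefficients of $\bL$.

If $|\alpha'|=1$, then $\bL^{(\alpha')}$ is a sum of operators $P'\de'$ with $P'\in\cP$. Indeed, $(D+2e)D$ has this form, and so do $(a\cdot\nabla)D$ and $(D+2e)(a\cdot\nabla)$. If $|\alpha'|=j\ge2$, then $\bL^{(\alpha')}$ is a sum of operators $P'\de'\de'$. By \eqref{JP}, these terms contribute at most $C\cN_s$ and $C\mathfrak a_{n+j-2}\cN_{s-j+2}$ respectively to $\gamma^{s-|\alpha|}\|Jf\|$.

For $g$ and $g_0$, note that $A$ is a sum of operators $K\de'$ with $K$ in the class $\cD^{1/2}$ of Appendix~\ref{SA}. Thus $\|AJ\theta\|\lesssim\sum_{\de'}\|\Gamma^{1/2}J\de'\theta\|$, and the same bounds follow. We obtain
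\[
\cN_s\le C\gamma^{-1/2}\Big(\gamma^s\|F\|_{L^2_\vr H^s}+\cN_s+\sum_{i=1}^s\mathfrak a_{n+i}\cN_{s-i}\Big).
\]
Fix $\gamma$ so that the term $\cN_s$ on the right is absorbed, at all orders up to $s$. By interpolation, $\mathfrak a_{n+i}\mathfrak a_{n+j}\lesssim\mathfrak a_{n+i+j}$. Induction and interpolation then give
\[
\cN_s\lesssim\sum_{i=0}^s\mathfrak a_{n+i}\|F\|_{L^2_\vr H^{s-i}}\lesssim\|F\|_{L^2_\vr H^s}+\mathfrak a_{n+s}\|F\|.
\]
We conclude by \eqref{small}.
\end{proof}

\subsection{Solvability; proof of Proposition~\ref{Plin}}
We return to the unweighted unknowns.

\emph{Existence for fixed $\mu>0$.} Assume first that the coefficients and $F$ are smooth in $(t,x)$, with $F$ supported in $0\le t\le2$. Constants in this step may depend on $\mu$. Introduce $\Upsilon=(\bS_u-\kappa\Delta)Z$, which is admissible by \eqref{defect}, and $\zeta=\theta|_{\vr=\rho_0}$. By \eqref{Lform}, problem \eqref{weak} becomes
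\begin{gather*}
(\bS_u-\kappa\Delta)Z=\Upsilon,\qquad b\big(\de_t\zeta+\nabla\cdot(u\zeta)-\kappa\Delta\zeta\big)=b\,\Upsilon_{\rm v}|_{\vr=\rho_0},\\
(\bG D_v\Lambda\Upsilon+\mathcal R,\Lambda Z')+(\beta\theta,\theta')+(b\zeta,\theta')_0=(F,\Xi'),
\end{gather*}
where $\mathcal R$ is a combination of $\Upsilon,Z,\kappa\nabla Z,\kappa\nabla^2Z$. Treat $Z,\zeta,\Upsilon$ as independent unknowns, only $\Upsilon$ being required to be admissible. Project the system on a bounded set of $x$-frequencies. The result is a linear ordinary differential equation in a Hilbert space, which we solve with zero data.

At each time, test the three equations with $(1+e)Z$, $\zeta$ and $\Upsilon$. The surface terms $(b\zeta,\Upsilon_{\rm v})_0$ cancel, and the term $\kappa\nabla^2Z$ in $\mathcal R$ is absorbed by the dissipation $\|eZ\|^2$. Gronwall's lemma bounds $(1+e)^{1/2}Z$, $\zeta$ and $\Upsilon$ in $L^2$, uniformly in the truncation.

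The same argument bounds all derivatives in $(t,x)$. The only new terms that need comment come from commutators with $b$. They pair a derivative of $\zeta$ with the trace of a derivative of $\Upsilon_{\rm v}$, and one of the two is of lower order. They are controlled by the identity $(g_0,\theta')_0=(\nabla g_0,\Xi')$, valid for admissible $Z'$.

For $t\ge2$ the coefficients are constant, and $\|\Lambda\Upsilon\|^2+\|\theta\|^2+|\zeta|_0^2$, computed at fixed time, is nonincreasing. Thus $Z$ and its derivatives grow at most linearly. Removing the truncation, we obtain a solution with $e^{-\gamma t}Z\in L^2(I;H^\infty)$ for every $\gamma>0$. By \eqref{defect} and uniqueness for transport-diffusion equations, $Z$ is admissible and $\zeta=\theta|_{\vr=\rho_0}$.

\emph{Uniform bounds.} Lemma~\ref{Lhigh} applies to this solution, and its estimate is uniform in $\mu$. Letting $\mu\to0$ in \eqref{weak} with the coefficients held fixed gives a solution for $\mu=0$. Mollifying the coefficients and $F$ in $(t,x)$, and passing to weak limits, removes the smoothness assumptions.

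\emph{Regularity in $\vr$.} Suppose that $\Xi$ is $H^j$ in $\vr$, with $0\le j<k$. Then $\theta$ and $\mathfrak p$ are $H^{j+1}$ in $\vr$, by admissibility and \eqref{strong}, at the cost of a fixed number of derivatives in $(t,x)$. Here we use that $\beta$ is $H^{k-1}$ in $\vr$ and that the coefficients of $\bL$ are $H^k$. Now \eqref{strong} reads
\[
\bL_{\rm hh}\Xi=F-\nabla\mathfrak p-\bL_{\rm hv}Y_{\rm v}.
\]
In this equation $\vr$ is only a parameter. By \eqref{Lform}, it is a transport-diffusion equation for $\Xi$ coupled to a transport equation for $(D_u-\kappa\Delta)\Xi$. Testing these with $(1+e)\Xi$ and $(D_u-\kappa\Delta)\Xi$ as above gives the standard tame estimates, now uniformly in $\kappa$ and $\mu$. Differentiating $j+1$ times in $\vr$, we find that $\Xi$ is $H^{j+1}$ in $\vr$, with a tame bound and a fixed loss in $(t,x)$. After $k$ steps, the formula for $\dot q$ gives \eqref{tame}.

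\emph{Uniqueness.} Let $\dot q\in E^\ell$ satisfy $\Phi'(q)\dot q=0$. Define $\Xi$ by \eqref{disp} and extend it beyond $T$ with compact support in time. The extension solves \eqref{weak} with some $F\in L^2$ supported in $t\ge T$. Lemma~\ref{Lbase} gives
\[
\|e^{-\gamma t}\Xi\|\lesssim\|e^{-\gamma t}F\|\le e^{-\gamma T}\|F\|
\]
for all large $\gamma$. Hence $\Xi=0$ for $t<T$. \qed

\section{Well-posedness and convergence}\label{S4}

The unknowns $(h,u)$ lose at most two derivatives with respect to $q$. After shifting $s$, it therefore suffices to prove the estimates of Theorems~\ref{T1} and~\ref{T2} for $q$. Set
\[
m=s+4\ell,\qquad\sigma=m+37\ell,
\]
and denote by $\mathfrak d=(h_0,u_0,\kappa,\mu)$ the data and parameters.

\subsection{Consistency}
Using $\de_th=-\nabla\cdot q$, we can write $\Phi(q)=\mathcal M[h]\de_tq+\mathcal Q(h,q)$. Here $\mathcal Q$ involves only $x$-derivatives, of order at most four, and integrals in $\vr$, and
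\[
\mathcal M[h]\Xi=(\bG Y)_{\rm h}+\nabla\int_{\rho_0}^\vr\sqrt\mu\,(\bG Y)_{\rm v}\,d\vr'.
\]
At fixed time, $(\mathcal M\Xi,\Xi')=(\bG Y,Y')$. The Lax--Milgram lemma and differentiation in $x$ show that $\mathcal M^{-1}$ is bounded on $L^2(I;H^r)$, uniformly in $\mu\in[0,1]$. In the equation $\mathcal M\Xi=F$, the terms other than $\bG_{\rm hh}\Xi$ are integrals in $\vr$. So each $\vr$-derivative of $\Xi$ costs at most two $x$-derivatives, and $\mathcal M^{-1}:X^{r+2k}\to X^r$ is uniformly bounded. By the resolvent identity, it is Lipschitz in $(h,\mu)$, with a further fixed loss.

The relations $\de_t^j\Phi(q)|_{t=0}=0$ therefore determine the Taylor coefficients $q_j=\de_t^j(q-\underline q)|_{t=0}$ uniquely. Each step loses a fixed number of derivatives, and the $q_j$ are Lipschitz functions of $\mathfrak d$. If $\kappa=\mu=0$, then $\mathcal M=\vr/h$ and $\mathcal Q$ is of first order, so each step loses exactly one derivative.

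Take $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
\[
q_a=\underline q+\sum_{j=0}^{\sigma+1}\frac{t^j}{j!}\,\vartheta\big(t(1-\Delta)^{1/2}/t_\star\big)q_j .
\]
Fix $t_\star$ so small that the corresponding thickness is at least $h_\star/2$ for $|t|\le1$. The $j$-th term is bounded in $\|\cdot\|_r$ by $C|q_j|_{X^{r-j}}$. With $s_1$ as in Theorem~\ref{T1} and $p$ large, it follows that:
\begin{itemize}
\item $q_a-\underline q$ is bounded, and Lipschitz in $\mathfrak d$, for the norm $\|\cdot\|_{\sigma+2\ell}$;
\item $1_{t>0}\Phi(q_a)$ is bounded in $E^\sigma$, so that $\|1_{t>0}\Phi(q_a)\|_\ell\lesssim T$;
\item for small $T$, condition \eqref{MH} holds for $q_a$ on $[0,T]$, with $\delta/2$ in place of $\delta$.
\end{itemize}

\subsection{Existence}
Define
\[
\Psi(\varphi)=1_{t>0}\Phi(q_a+\varphi)=\Phi(q_a+\varphi)-\Phi(q_a)+1_{t>0}\Phi(q_a).
\]
There is $c_0\in(0,1]$ such that Proposition~\ref{Plin} applies to $q_a+\varphi$, with $h_\star/4$ and $\delta/4$, whenever $\varphi\in E^{2\ell}$ and $\|\varphi\|_{2\ell}\le c_0$. This fixes $\mu_0$. For such $\varphi$ and $r\le\sigma-\ell$,
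\[
\|\Psi(\varphi)\|_r\lesssim1+\|\varphi\|_{r+\ell},\qquad
\|\Psi'(\varphi)^{-1}F\|_r\lesssim\|F\|_{r+\ell}+\|\varphi\|_{r+\ell}\|F\|_\ell .
\]
If $r\ge\ell$ and $\varphi,\varphi+\chi$ lie in this ball and are bounded in $E^{r+\ell}$, then also
\begin{equation}\label{taylor}
\|\Psi'(\varphi)\chi\|_r\lesssim\|\chi\|_{r+\ell},\qquad
\|\Psi(\varphi+\chi)-\Psi(\varphi)-\Psi'(\varphi)\chi\|_r\lesssim\|\chi\|_{r+\ell}^2 .
\end{equation}

We use the classical form of the Nash--Moser iteration (see \cite{SR}), and include the argument to check that it is uniform. Choose a smooth kernel on $\R^{1+d}$, compactly supported in $\{t>0\}$, with integral one and vanishing moments of orders $1,\dots,\sigma$. Let $\Pi_N$ be convolution with this kernel at scale $1/N$. It acts on $E^r$, and for $r\le r'\le\sigma$,
\[
\|\Pi_Nf\|_{r'}\lesssim N^{r'-r}\|f\|_r,\qquad\|f-\Pi_Nf\|_r\lesssim N^{r-r'}\|f\|_{r'}.
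\]
Set $N_{j+1}=N_j^{3/2}$, $\varphi_0=0$, and
\[
\chi_j=\Psi'(\varphi_j)^{-1}\Psi(\varphi_j),\qquad\varphi_{j+1}=\varphi_j-\Pi_{N_j}\chi_j .
\]
Let $\varepsilon_j=\|\Psi(\varphi_j)\|_\ell$ and $M_j=1+\|\varphi_j\|_\sigma$. As long as the iterates stay in the ball, we have $\|\chi_j\|_0\lesssim\varepsilon_j$ and $\|\chi_j\|_{\sigma-2\ell}\lesssim M_j$. By \eqref{taylor},
\[
M_{j+1}\lesssim N_j^{2\ell}M_j,\qquad\varepsilon_{j+1}\lesssim N_j^{4\ell}\varepsilon_j^2+N_j^{4\ell-\sigma}M_j .
\]
Take $N_0$ large, and then $T$ so small that $\varepsilon_0\le N_0^{-\sigma/2}$. Since $\sigma>36\ell$, induction gives $M_j\le N_j^{5\ell}$ and $\varepsilon_j\le N_j^{-\sigma/2}$.

The increment $\varphi_{j+1}-\varphi_j$ is thus $O(N_j^{-\sigma/2})$ in $E^0$ and $O(N_j^{7\ell})$ in $E^\sigma$. By interpolation it is $O(N_j^{-1})$ in $E^m$. The iterates therefore stay in the ball and converge in $E^m$ to a limit $\varphi$ with
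\[
\Psi(\varphi)=0,\qquad\|\varphi\|_m\lesssim N_0^{-1}.
\]
Then $q=q_a+\varphi$ is the required solution.

\subsection{Uniqueness and convergence}
Let $r\in\{0,s\}$, let $\varphi$ be the solution just constructed, and let $\chi\in E^{r+4\ell}$ be small. Proposition~\ref{Plin} and \eqref{taylor} give
\[
\|\chi\|_r\lesssim\|\Psi(\varphi+\chi)\|_{r+\ell}+\|\chi\|_{r+2\ell}^2,
\qquad\text{and}\qquad\|\chi\|^2_{r+2\ell}\lesssim\|\chi\|_r\|\chi\|_{r+4\ell}.
\]
Hence, if $\|\chi\|_{r+4\ell}$ is below a fixed constant,
\begin{equation}\label{stab}
\|\chi\|_r\lesssim\|\Psi(\varphi+\chi)\|_{r+\ell}.
\end{equation}
The same holds with $T$ replaced by any $T'\in(0,T]$.

Any other solution with the same data has the same Taylor coefficients at $t=0$. If $s_0$ is large, its difference $\chi$ with $q$, extended by zero, therefore belongs to $E^{4\ell}$. Suppose that $\chi$ vanishes for $t<t_0$, with $t_0<T$. Its norm on $(-1,T')$ tends to zero as $T'\searrow t_0$. So \eqref{stab} with $r=0$ shows that $\chi$ vanishes beyond $t_0$. This proves uniqueness and completes the proof of Theorem~\ref{T1}.

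Now let $\varphi,\varphi'$ be the solutions associated with $\mathfrak d,\mathfrak d'$, and let $|\mathfrak d-\mathfrak d'|$ be the distance that appears in Theorem~\ref{T2}. Both $\varphi$ and $\varphi'$ are as small as we wish in $E^m$ if $N_0$ is large. The maps $\Phi$ and $q_a$ are Lipschitz in $\mathfrak d$, with a fixed loss for $\Phi$. Therefore
\[
\|\Psi_{\mathfrak d}(\varphi')\|_{s+\ell}=\|\Psi_{\mathfrak d}(\varphi')-\Psi_{\mathfrak d'}(\varphi')\|_{s+\ell}\lesssim|\mathfrak d-\mathfrak d'| .
\]
By \eqref{stab}, $\|\varphi-\varphi'\|_s\lesssim|\mathfrak d-\mathfrak d'|$. Adding the difference of the approximate solutions proves Theorem~\ref{T2}. \qed

\section{Sharpness of the thresholds}\label{S5}

We prove Theorem~\ref{T3}, and may assume that $R>0$. Take $\underline u=U(\vr)e_1$, and put $m=\underline h/\vr$ and $\epsilon=\kappa\xi\in\{0,1\}$. For a mode as in the theorem, with $\dot u$ parallel to $e_1$, the linearized equations are
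\[
(\lambda+\epsilon+iU)\dot h=-i\underline h\dot u,\qquad\vr(\lambda+iU)\dot u=-i\dot\psi,\qquad\dot\psi''=-\dot h .
\]
They reduce to
\begin{equation}\label{TG}
\dot\psi''=\frac{m}{Q(U)}\dot\psi,\qquad\dot\psi(\rho_0)=\rho_0\dot\psi'(\rho_0),\qquad\dot\psi'(\rho_1)=0,
\end{equation}
where $Q(U)=(\lambda+iU)(\lambda+\epsilon+iU)$. We need a nonzero solution with $\operatorname{Re}\lambda>0$ and $m\ge R\,U'^2$. We first prescribe the argument of $\dot\psi'/\dot\psi$ as a function of $U$, and then deduce the profile.

\begin{lemma}\label{Langle}
Let $\epsilon=0$ and $R<1/4$, or $\epsilon=1$ and $R<1$. There are $\lambda>0$, $L>0$ and an odd, absolutely continuous function $\phi:[-L,L]\to(-\frac\pi2,\frac\pi2)$ such that, with $c=\operatorname{Re}(e^{i\phi}/Q)$,
\begin{equation}\label{angle}
\inf\phi'>0,\qquad\phi'^2\ge4Rc\cos\phi\ \text{ a.e.},\qquad c(L)=0 .
\end{equation}
\end{lemma}

\begin{proof}
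If $\epsilon=0$, take $\lambda=1$, write $U=\tan\alpha$, and let $\phi=\nu\alpha$ with $2\sqrt R<\nu<1$. Then $\phi'=\nu\cos^2\alpha$ and
\[
c\cos\phi=\cos^2\alpha\,\big(\cos^2\alpha-\sin^2(\alpha-\phi)\big)\le\cos^4\alpha .
\]
Moreover $c=\cos^2\alpha\cos(2\alpha-\phi)$ vanishes at $\alpha=\pi/(4-2\nu)<\pi/2$.

If $\epsilon=1$, put $\tau=\tan\phi$. The second condition in \eqref{angle} becomes
\begin{equation}\label{tau}
\tau'^2\ge4R(1+\tau^2)\,\frac{\lambda(\lambda+1)+(2\lambda+1)\tau U-U^2}{(\lambda^2+U^2)((\lambda+1)^2+U^2)},
\end{equation}
and $c$ has the sign of the fraction. Choose $\nu\in(\sqrt R,1)$ and $L_0>0$ with $R(1+L_0^2)<\nu^2$. Let $X=\tau/U$. Define
\[
\tau=L_0^{1-\nu}U^\nu\ \text{ on }[U_0,2L_0],\qquad\tau=\tau(U_0)(U/U_0)^{1/4}\ \text{ on }[0,U_0],
\]
where $U_0$ is determined by $X(U_0)=100$.

For $\lambda=0$, the right-hand side of \eqref{tau} is $4R(1+\tau^2)(X-1)/(1+U^2)$. It is nonpositive if $X\le1$, and smaller than $4\nu^2(X-1)$ if $X>1$. On $[U_0,2L_0]$ we have $\tau'^2=\nu^2X^2\ge4\nu^2(X-1)$. On $(0,U_0]$ we have $\tau'^2=X^2/16>4X$. So \eqref{tau} holds strictly for $\lambda=0$.

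For $\lambda\in(0,1]$ and $U\le U_0$, the right-hand side is at most $4(1/U+3X)$, whereas $\tau'^2$ is a constant multiple of $U^{-3/2}$. Hence \eqref{tau} holds on an interval $(0,U_1]$ independent of $\lambda$. By uniform convergence it holds on $[U_1,2L_0]$ for small $\lambda$. For such $\lambda$ we have $c(0)>0>c(2L_0)$, so $c$ has a zero $L\in(0,2L_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
\emph{Step 1: a mode for Neumann conditions.} By \eqref{angle}, the equation
\[
\mathsf x\cos\phi+\frac{Rc}{\mathsf x}=\phi'
\]
has a root $\mathsf x(U)\ge\phi'/2$, which is integrable on $[-L,L]$. Let $r(U)>0$ solve
\[
\frac{r'}r=-\mathsf x\sin\phi+\frac R{\mathsf x}\operatorname{Im}\frac{e^{i\phi}}Q .
\]
It is bounded above and below. Define a variable $y$ by $dy/dU=-\mathsf x/r$ and $y(L)=0$. Then $U$ is a Lipschitz function of $y\in[0,y_1]$, decreasing from $L$ to $-L$.

Put $m=R(dU/dy)^2=Rr^2/\mathsf x^2$ and $\omega=-ire^{-i\phi}$. The equations for $r$ and $\mathsf x$ are the real and imaginary parts of
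\[
\frac{d}{dU}\log\omega=\frac{\mathsf x}r\,\omega-\frac{Rr}{\mathsf xQ\omega},\qquad\text{that is,}\qquad\frac{d\omega}{dy}+\omega^2=\frac mQ .
\]
Thus $\dot\psi=\exp\int\omega\,dy$ solves $\dot\psi_{yy}=m\dot\psi/Q$.

Since $c(L)=0$ and $\arg Q(L)\in(0,\pi)$, we have $\arg Q-\phi=\pm\pi/2$ at $U=\pm L$. Hence $Q\omega=r|Q|$ at $y=0$, and $Q\omega=-r|Q|$ at $y=y_1$. Add to $m$ a Dirac mass of weight $r|Q|$ at each endpoint. Outside $[0,y_1]$, extend $m$ by zero and $U$ by constants. A mass $m_0$ makes $\omega$ jump by $m_0/Q$. So $\dot\psi$ extends to a solution with $\dot\psi_y=0$ outside $[0,y_1]$, and $m\ge R(dU/dy)^2$ as measures.

\emph{Step 2: the free surface and smoothing.} For small $a>0$, set $\vr=\rho_0+a(1+y)$ and use the coefficient $a^{-2}m$ in \eqref{TG}. This preserves the equation and the inequality $m\ge RU'^2$. The surface condition becomes $\dot\psi_y=(a/\rho_0)\dot\psi$ at $y=-1$.

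Let $\mathcal E_a(\lambda)$ be the value of $\dot\psi_y$ beyond $y_1$, for the solution with this surface condition and $\dot\psi(-1)=1$. It is holomorphic on $\{\operatorname{Re}\lambda>0\}$ and converges locally uniformly to $\mathcal E_0$ as $a\to0$. By Step 1, $\mathcal E_0$ has a zero. It is not identically zero, because $\lambda^2\mathcal E_0(\lambda)\to\int dm>0$ as $\lambda\to+\infty$. By Hurwitz's theorem, $\mathcal E_a$ has an isolated zero for small $a$.

Fix such an $a$. Mollify $m$ and $U$ with the same nonnegative kernel, and add a small positive constant to $m$. Jensen's inequality preserves $m\ge RU'^2$. The new coefficients $m$ converge weakly as measures, and the new $U$ converge uniformly. The Volterra equation for $\dot\psi$ then shows that the corresponding holomorphic functions converge locally uniformly. A second application of Hurwitz's theorem gives a smooth profile, with $\underline h=\vr m>0$, for which \eqref{TG} has a nonzero solution with $\operatorname{Re}\lambda>0$.

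\emph{Step 3: the last assertion.} Suppose that Theorems~\ref{T1} and~\ref{T2} held with one threshold replaced by a smaller number. Choose $R$ strictly between the two values, and take the corresponding shear flow. Difference quotients of solutions near this flow are bounded in $X^s_T$, and converge weakly to solutions of the linearized system. The linear solution operator is therefore bounded from $X^{s_1}$ to $X^s_T$, uniformly in the relevant $\kappa$.

This operator is a Fourier multiplier in $x$, with values in the operators from $H^k(I)$ to $L^2(0,T;H^k(I))$, and it is continuous in the frequency. It must then grow at most polynomially in the frequency, uniformly in $\kappa$. The modes above, with $\xi\to\infty$, contradict this.
\end{proof}

\appendix
\section{Commutator estimates}\label{SA}

We use the operators \eqref{ops} on $\R^{1+d}$, with $\vr$ fixed. All bounds are uniform in $\vr$, in $\kappa\in[0,1]$ and in large $\gamma$. They involve only finitely many derivatives of the coefficients.

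For $m\in\mathbb Z$ and $r\in\frac12\mathbb Z$, set $\|f\|_{m,r}=\|\Gamma^rA^mf\|$. We write $K=O(\Gamma^rA^m)$ if
\[
\|Kf\|_{m',r'}\lesssim\|f\|_{m'+m,r'+r}
\]
for all $(m',r')$ in a fixed bounded range, large enough for our purposes. For $r\in\frac12\mathbb N$, let $\cD^r$ be the class of differential operators in $x$ of the form
\[
\sum_{|\alpha|\le2r}\gamma^{r-|\alpha|/2}a_\alpha(t,x)(\sqrt\kappa\,\nabla)^\alpha,
\]
with matrix coefficients bounded together with sufficiently many derivatives. By the Leibniz rule,
\[
[S,\cD^r]\subset\cD^r,\qquad[A,\cD^r]\subset\cD^{r+1/2},\qquad[A,e]\in\cD^1 .
\]

\begin{lemma}\label{LA1}
We have $O(\Gamma)\subset O(A)$ and $\cD^r\subset O(\Gamma^r)$. For $\lambda\ge0$ and $\bN\in\cD^0$,
\[
(A+\lambda)^{-1}=O(A^{-1}),\qquad(\gamma+\lambda)(A+\bN+\lambda)^{-1}=O(1).
\]
\end{lemma}

\begin{proof}
The symbol of $\Gamma^r$ satisfies $|\de_\xi^\alpha\Gamma^r|\lesssim\Gamma^r\langle\xi\rangle^{-|\alpha|}$ uniformly. The standard calculus in $x$ therefore gives
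\[
|([S,\Gamma^{2r}]f,f)|\lesssim\|\Gamma^rf\|^2,\qquad\|\Gamma^{r'}Kf\|\lesssim\|\Gamma^{r'+r}f\|\quad\text{for }K\in\cD^r .
\]
The operator $A+\lambda$ is inverted by solving a transport-diffusion equation. Testing $(A+\lambda)f$ with $\Gamma^{2r}f$ and with $\Gamma^{2r+1}f$ yields
\[
(\gamma+\lambda)\|\Gamma^rf\|+\|\Gamma^{r+1}f\|\lesssim\|\Gamma^r(A+\lambda)f\|.
\]
Since $A+\lambda$ commutes with $A$, this proves $O(\Gamma)\subset O(A)$ and the resolvent bounds for $\bN=0$. The bound for $K\in\cD^r$ extends from $m'=0$ to all $m'$ by induction, using
\[
AK=KA+[A,K],\qquad A^{-1}K=KA^{-1}-A^{-1}[A,K]A^{-1}.
\]
In particular $\bN=O(1)$, and a Neumann series gives the last bound.
\end{proof}

For large $\gamma$ the operator $A+\bN$ is maximal accretive and invertible. Its square root is given by (see \cite[\S V.3.11]{Ka})
\begin{equation}\label{bala}
(A+\bN)^{-1/2}=\frac1\pi\int_0^\infty\lambda^{-1/2}(A+\bN+\lambda)^{-1}d\lambda,\qquad(A+\bN)^{1/2}=(A+\bN)(A+\bN)^{-1/2}.
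\end{equation}
The same formula applies to its adjoint. With Lemma~\ref{LA1}, it gives $\gamma^{1/2}J=O(1)$ and $(\gamma+\lambda)^{1/2}A^{1/2}(A+\lambda)^{-1}=O(1)$.

\begin{lemma}\label{LA2}
For $K\in\cD^r$ and $\bN\in\cD^0$,
\begin{gather}
JKJ^{-1}=K+O(\Gamma^{r+1/2}A^{-1}),\qquad JeJ^{-1}=e+O(\Gamma A^{-1}),\label{A2}\\
(A+\bN)^{-1/2}A^{1/2}=1-\tfrac12\bN A^{-1}+O(\Gamma^{1/2}A^{-2}).\label{A3}
\end{gather}
\end{lemma}

\begin{proof}
Put $K_0=K$ and $K_{j+1}=(A+\bN)K_j-K_jA$. If $K_1\in\cD^{r_1}$, then $K_j\in\cD^{r_1+(j-1)/2}$ for $j\ge1$. Iterating the resolvent identity gives
\[
(A+\bN+\lambda)^{-1}K=\sum_{j=0}^3(-1)^jK_j(A+\lambda)^{-j-1}+(A+\bN+\lambda)^{-1}K_4(A+\lambda)^{-4}.
\]
Insert this in \eqref{bala} and compose on the right with $A^{1/2}$. We have
\[
\frac1\pi\int_0^\infty\lambda^{-1/2}(A+\lambda)^{-j-1}d\lambda=c_jA^{-j-1/2},\qquad c_0=1,\quad c_1=\tfrac12 .
\]
The last term contributes $O(\Gamma^{r_1+3/2}A^{-3})$, since $\int_0^\infty\lambda^{-1/2}(\gamma+\lambda)^{-3/2}d\lambda\lesssim1$. Using $O(\Gamma)\subset O(A)$, we conclude that
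\[
(A+\bN)^{-1/2}KA^{1/2}=K-\tfrac12K_1A^{-1}+O(\Gamma^{r_1+1/2}A^{-2}).
\]
For \eqref{A2}, take $\bN=0$, with $r_1=r+\frac12$ in general and $r_1=1$ for $K=e$. For \eqref{A3}, take $K=1$, so that $K_1=\bN$ and $r_1=0$.
\end{proof}

\end{document}
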